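\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{proof}{\noindent{\bf Proof}.\ }{\hspace*{\fill}$\Box$\par\vskip 4mm}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\text{\sc opt}}

\title{\textbf{PTAS for the capacitated minimum spanning tree problem
on the plane for all values of~$k$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $n$ points in the Euclidean plane are to be connected to
an origin $O$. The \emph{capacitated minimum spanning tree problem}
asks for a shortest spanning tree in which no subtree hanging from $O$
has more than $k$ points.

The problem has been known to be $\mathcal{NP}$-hard since 1978. For
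unrestricted $k$, the best ratio available so far is $2+\eps$, a
consequence of the recent approximation scheme for vehicle routing.

We give a deterministic polynomial-time approximation scheme (PTAS) for
all values of $k$. It respects the capacity exactly, uses no Steiner
points, and extends to any number of origins. The main step is a
reduction to a problem with a constant number of classes of points, in
which the capacity is enforced only on average.
\end{abstract}

\section{Introduction}

The \emph{capacitated minimum spanning tree problem} ($k$-CMST) is the
basic capacitated version of the minimum spanning tree problem
\cite{EW66,JR05,P78}. Its input consists of a set $P$ of $n$ points, an
origin $O$, the distances between them, and an integer $k$. A spanning
tree of $P\cup\{O\}$ is feasible if every component left after deleting
$O$ has at most $k$ points. We seek a feasible tree of minimum length.

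The problem arose sixty years ago in the design of centralized computer
networks \cite{EW66}. There $O$ is a central processor, the points are
terminals, and one line leaving the processor can carry the traffic of
at most $k$ terminals. It is also a special case of the \emph{airports
and railways problem} \cite{AAM16}, where the points are covered by
trees of size at most $k$ and every tree pays for opening an airport at
one of its vertices.

Papadimitriou \cite{P78} proved that $k$-CMST is $\mathcal{NP}$-hard,
even in the Euclidean case. Altinkemer and Gavish \cite{AG88} gave a
$3$-approximation for metric instances, and Jothi and Raghavachari
\cite{JR05} lowered the ratio to $2.9$ in the plane. For airports and
railways in the plane, Adamaszek, Antoniadis and M\"omke \cite{AAM16}
found a PTAS when all opening costs are equal, a case that does not
include $k$-CMST. For general opening costs there is a quasi-polynomial
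scheme that exceeds the capacity and allows Steiner points
\cite{AAKM18}, and a recent constant factor approximation \cite{ZX26}.

More is known about the \emph{$k$-tour cover} (capacitated vehicle
routing) problem in the plane, where tours take the place of trees.
Haimovich and Rinnooy Kan \cite{HK85} gave a PTAS for very small $k$,
and Das and Mathieu \cite{DM15} a quasi-polynomial scheme for all $k$.
Adamaszek, Czumaj and Lingas \cite{ACL09} reached polynomial time for
$k\le 2^{\log^{\delta}n}$, where $\delta$ depends on $\eps$. Sitters
\cite{S25} obtained time $n^{\O(\log\log n)}$ for all $k$, and very
recently Friggstad et al.\ \cite{FGMRS26} announced a PTAS. Doubling a
tree gives a tour, and deleting an edge of a tour gives a tree, so this
PTAS yields a $(2+\eps)$-approximation for $k$-CMST. We know of no
better published ratio for unrestricted $k$.

Our \textbf{main result} is a PTAS for $k$-CMST in the Euclidean plane,
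with $k$ part of the input. It holds more generally for the airports
and railways problem with any $1$-Lipschitz opening costs. This covers
$k$-CMST with any number of origins, as well as the equal opening costs
of \cite{AAM16}.

We start from the key idea of \cite{ACL09}. The instance is cut into
rings of bounded radius ratio, the radial lower bound pays for moving
points to a few \emph{locations}, and routes that meet at the same
locations exchange their points. For large $k$ we can afford to move
only a constant number of vertices of each tree. These vertices
determine the \emph{type} of the tree, and we show that it suffices to
respect the capacity on average within each type. The difficulty
specific to spanning trees is that they may branch only at their own
points. A location or a portal used as a branching vertex would be a
Steiner point, and removing Steiner points can cost a constant factor.
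Both our reduction and our dynamic program are designed to avoid this.

Several other ingredients are borrowed. Our bundle problem is a tree
analogue of the $m$-paths problem to which Sitters \cite{S25} reduces
vehicle routing. The distinction between few and many routes, and the
collection of overload in extra routes, follow Grandoni, Mathieu and
Zhou \cite{GMZ23}. The dynamic program uses Arora's shifted quadtree
\cite{A98}, edges between cells in the manner of \cite{BGK16,T04}, and
the rank-based method \cite{BCKN15}, which was applied to geometric
approximation schemes in \cite{KNW21}. It also rounds flows on cell
boundaries (Lemma~\ref{lem:round}). We have not compared this step with
the algorithm of \cite{FGMRS26}, and claim no priority for it.

Section~\ref{sec:prel} fixes the notation and collects three facts.
Section~\ref{sec:ptas} derives the PTAS from an algorithm for the
bundle problem, which is given in Section~\ref{sec:bundle}. Open
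questions are left to the last section.

We prove the ratio $1+\O(\eps)$ with an absolute hidden constant, which
is enough after rescaling $\eps$. Operations on real numbers are
counted at unit cost.

\section{Preliminaries}
\label{sec:prel}

From now on, an instance of $k$-CMST is a multiset $P$ of $n$ points in
the plane, an integer $k$, and \emph{opening costs} $a(p)\ge0$ such that
\begin{equation}
\label{eq:lip}
  |a(p)-a(q)|\le |pq| \qquad\text{for all } p,q .
\end{equation}
We extend $a$ to the plane by $a(x)=\min_{p\in P}(a(p)+|px|)$, which
preserves (\ref{eq:lip}). A solution is a forest of rooted trees with
vertex set $P$, each tree having at most $k$ vertices. The \emph{cost}
of a tree $T$ is its length $\ell(T)$ plus the opening cost of its
root. The minimum total cost is $\opt(P)$, or just $\opt$. The
classical problem is the case $a(p)=|Op|$. With several origins, $a(p)$
is the distance to the nearest one.

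By (\ref{eq:lip}), a tree costs at least $a(p)$ for each of its
vertices $p$. This gives the radial lower bound, cf.\ \cite{AG88,HK85}.

\begin{fact}
\label{fact:rad}
$\opt(P)\ge\frac1k\sum_{p\in P}a(p)$.
\end{fact}

We also need a form of the classical degree bound for spanning trees in
the plane.

\begin{fact}
\label{fact:deg}
A rooted tree in the plane can be changed in polynomial time, keeping
its vertices and its root and not increasing its length, so that every
vertex has at most five children. After that, moving vertices changes
the cost by at most seven times the sum of their displacements.
\end{fact}

\begin{proof}
While some $v$ has children $u\ne u'$ with $|uu'|\le|uv|$, make $u$ a
child of $u'$. Each step increases the sum of the depths, counted in
edges, so there are at most quadratically many steps. At the end any
two children of $v$ form an angle of more than $60^\circ$ at $v$. The
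last statement follows from (\ref{eq:lip}), as all degrees are at most
six.
\end{proof}

Two partitions of a set $X$ \emph{fit} if the only partition coarser
than both is $\{X\}$.

\begin{fact}{\rm\bf\cite{BCKN15}}
\label{fact:rank}
Given a family $\mathcal A$ of weighted partitions of a nonempty set
$X$, one can find in time $|\mathcal A|^{\O(1)}2^{\O(|X|)}$ a subfamily
$\mathcal A'$ of size at most $2^{|X|}$ with the following property. If
$\pi\in\mathcal A$ fits a partition $\pi^*$ of $X$, then some
$\pi'\in\mathcal A'$ of no larger weight fits $\pi^*$.
\end{fact}

\section{PTAS for all values of $k$}
\label{sec:ptas}

We first split the instance into parts that have a single scale. For
each part we then treat three cases: $k$ is small, $n/k$ is small, or
both are large. Let $1/\eps\ge4$ be an integer, and put
\[
  \kappa=3^{1/\eps},\qquad R=\frac{2\kappa}{\eps},\qquad
  \beta=\frac{\eps}{100R},\qquad \delta=\eps\beta,\qquad
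  \gamma=\eps\delta .
\]
A \emph{constant} is a number that depends only on $\eps$.

\subsection{Rings and squares}

Call an instance \emph{bounded} if, after scaling, its diameter is at
most $R$ and the opening costs of its points lie in $[1,R]$. The next
lemma adapts the ring decomposition of \cite{ACL09}, itself modeled on
Baker's shifting \cite{B94}.

\begin{lemma}
\label{lem:rings}
In polynomial time one can list $\O(n^2)$ partitions of $P$ into
bounded instances and single points, such that the parts $P_i$ of some
listed partition satisfy $\sum_i\opt(P_i)\le(1+3\eps)\opt(P)$.
\end{lemma}

\begin{proof}
Each point with $a(p)=0$ is a part by itself. Choose $\theta,\xi$
independently and uniformly from $[0,1)$. The $i$-th \emph{ring}
consists of the points with
$\kappa^{i+\theta}\le a(p)<\kappa^{i+1+\theta}$. If $A$ is the largest
opening cost in a ring, cut this ring by a square grid of side $A/\eps$
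translated by $(\xi A/\eps,\xi A/\eps)$. Dividing by $A/\kappa$ shows
that the parts are bounded. The partition changes at $\O(n)$ values of
$\theta$, and for fixed $\theta$ at $\O(n)$ values of $\xi$, so we can
list all outcomes.

Take an optimal forest. Delete every edge joining two parts and make
its lower endpoint a root. For an edge $uv$ with $a(u)\le a(v)$ this
raises the cost by at most $a(v)-|uv|\le a(u)$. Suppose $a(u)>0$. The
endpoints lie in different rings with probability at most
$\ln(a(v)/a(u))/\ln\kappa\le\eps|uv|/a(u)$. If they share a ring, the
grid separates them with probability at most
$2\eps|uv|/A\le2\eps|uv|/a(u)$. The expected increase due to $uv$ is
thus at most $3\eps|uv|$.
\end{proof}

It is therefore enough to solve bounded instances, and we assume that
$P$ is bounded and scaled accordingly. Then $\opt\ge\max\{1,n/k\}$, and
the number of trees in a solution is at most its cost.

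\subsection{Locations and small values of $k$}

Enclose $P$ in a square of side $R$ and subdivide it by a grid of
spacing $\gamma$. The grid points are called \emph{locations}. Their
number $Z$ is a constant, and every point is within distance $\gamma$
of its nearest location.

\begin{claim}
\label{cl:small}
If $k\le1/\beta$, a $(1+\O(\eps))$-approximation can be found in
polynomial time.
\end{claim}

\begin{proof}
Move every point to its nearest location. By Facts \ref{fact:rad} and
\ref{fact:deg}, transferring a solution in either direction costs at
most $7\gamma n\le7\eps n/k\le7\eps\cdot\opt$. Now a tree is described
by a multiset of at most $k$ locations. There is a constant number of
such multisets, and we try all multiplicities for them.
\end{proof}

\subsection{Bundles and instances with few trees}

An instance of the \emph{bundle problem} consists of a multiset $P$ of
points and $r$ \emph{classes}. Class $c$ has an allowed set
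$P_c\subseteq P$, integers $n_c\ge0$ and $m_c\ge1$, and two additional
vertices $s_c,t_c$, its \emph{terminals}, whose positions may coincide.
A solution consists of
\begin{itemize}
\item a partition of $P$ into sets $S_c\subseteq P_c$ with $|S_c|=n_c$,
  and
\item for each $c$, a connected multigraph $G_c$ on the vertex set
  $S_c\cup\{s_c,t_c\}$ that contains $m_c$ edge-disjoint
  $s_c$--$t_c$ paths.
\end{itemize}
The total length is to be minimized. A solution is \emph{normal} if
each $G_c$ consists of $m_c$ internally vertex-disjoint $s_c$--$t_c$
paths together with a forest rooted at the vertices of these paths, in
which every vertex has at most five children. A normal solution has
$\nu=|P|+\sum_c m_c$ edges.

\begin{claim}
\label{cl:normal}
Any solution can be made normal in polynomial time without increasing
its length.
\end{claim}

\begin{proof}
Find $m_c$ edge-disjoint simple paths in $G_c$. Since $G_c$ is
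connected, the remaining edges contain a forest that joins every other
vertex to exactly one vertex of the paths. Discard all other edges and
apply Fact~\ref{fact:deg} to the forest. If an inner vertex lies on
several paths, keep it on one and shortcut it on the others.
\end{proof}

The following theorem is proved in Section~\ref{sec:bundle}.

\begin{theorem}
\label{th:bundle}
Fix $r$ and $\eta>0$. Given a feasible instance of the bundle problem
with $r$ classes and optimum $B$, contained in a square of side $D$,
one can find a solution of length at most $(1+\eta)B+\eta D$ in time
polynomial in $\nu$.
\end{theorem}

We always use it with $D=R$ and $\eta=\eps/R$, so the length is at most
$(1+\eps)B+\eps\cdot\opt$. Feasibility is a bipartite matching problem,
and infeasible instances are skipped. To \emph{guess} a value means to
try all possibilities and keep the cheapest forest obtained.

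\begin{claim}
\label{cl:few}
For every constant $M$, if $n/k\le M$, then a
$(1+\O(\eps))$-approximation can be found in polynomial time.
\end{claim}

\begin{proof}
Take an optimal forest with the fewest trees. At most $2M$ trees have
more than $k/2$ points. The roots of the other trees are at mutual
distances greater than $1$, since otherwise we could join two of them
by an edge and save an opening cost. So there are at most $2M+\O(R^2)$
trees. Guess their roots and sizes. For each tree create a class with
both terminals at its root, with $m_c=1$, and with all non-root points
allowed. Apply Theorem~\ref{th:bundle} to the non-root points and take
a spanning tree of each $G_c$.
\end{proof}

\subsection{Junctions and types}

In the remaining case $k>1/\beta$ and $n/k>M$, for a constant $M$ fixed
below. We begin by simplifying an optimal forest.

\begin{claim}
\label{cl:short}
There is a solution $F$ of cost at most $(1+\eps)\opt$ in which every
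vertex has at most five children and every tree has length at most
$10R/\eps$.
\end{claim}

\begin{proof}
Apply Fact~\ref{fact:deg} to an optimal forest. While some tree is too
long, take a lowest vertex $v$ in it whose subtree has length at least
$R/\eps$. This subtree has length at most $5(R/\eps+R)\le10R/\eps$, so
$v$ is not the root. Detach it and make $v$ a root. This costs at most
$R$, which is at most $\eps$ times the length of the detached subtree.
Detached subtrees are not cut again.
\end{proof}

\begin{claim}
\label{cl:junc}
Every tree $T$ of $F$ has a set $J$ of at most $4\ell(T)/\delta+2$
vertices, called \emph{junctions}, which contains the root and has the
following property. Each component of $T-J$ has one neighbor above it
and at most one below it, and lies within distance $2\delta$ of each of
these neighbors.
\end{claim}

\begin{proof}
Let $d(v)$ be the length of the path from the root to $v$. For
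$\theta\in[0,\delta)$, mark the edge from a parent $u$ to a child $v$
if $(d(u),d(v)]$ meets $\theta+\delta\mathbb Z$. By averaging, some
$\theta$ marks at most $\ell(T)/\delta$ edges. Take the root and the
endpoints of the marked edges, and close this set under lowest common
ancestors. This at most doubles its size and gives $J$.

If a component had two neighbors below it, it would contain their
lowest common ancestor. No edge incident to a component is marked.
Hence all its vertices, and its lower neighbor if any, are within
distance $\delta$ of its upper neighbor.
\end{proof}

The \emph{type} of $T$ is the rooted tree on $J$ in which the parent of
a junction is the nearest junction above it, and each node $x$ is
labeled by its nearest location $z(x)$. We regard types up to
isomorphism. For a type $\tau$, let $d_\tau$ be its number of nodes and
$z_\tau$ the label of its root. Since $d_\tau\le40R/(\eps\delta)+2$,
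the number $r_0$ of all possible pairs (type, node) is a constant. We
set $M=(RZ+r_0)/\eps$. Let $m$ be the number of trees of $F$ and $j$
the total number of junctions. Every tree $T$ costs at least
$\ell(T)+1$, and so
\begin{equation}
\label{eq:counts}
  m\le2\,\opt,\qquad \gamma j\le 8\eps\cdot\opt,\qquad
  RZ+r_0\le\eps\cdot\opt .
\end{equation}

Assign each component of $T-J$ to its lower neighbor if it has one, and
to its upper neighbor otherwise. We guess the number $m_\tau$ of trees
of each type $\tau$, and for each node $x$ of $\tau$ the total number
$n_{\tau,x}$ of points assigned to $x$ in these trees. We consider only
guesses with
\begin{equation}
\label{eq:load}
  \sum_x n_{\tau,x}\le (k-d_\tau)\,m_\tau
  \qquad\text{for every }\tau ,
\end{equation}
which holds for $F$. A guess defines a bundle instance on $P$ with two
classes for every node $x$ of every type with $m_\tau\ge1$.
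\begin{itemize}
\item The \emph{main class} takes $n_{\tau,x}$ points within distance
  $3\delta$ of $z(x)$. It requires $m_\tau$ paths from $s_c=z(x')$ to
  $t_c=z(x)$, where $x'$ is the parent of $x$, or $x'=x$ if $x$ is the
  root.
\item The \emph{reserve class} takes $m_\tau$ points within distance
  $\gamma$ of $z(x)$. It has both terminals at $z(x)$ and requires one
  path.
\end{itemize}
The reserve classes set aside real points at which the trees will
branch.

\begin{lemma}
\label{lem:guess}
For the guess that agrees with $F$, the optimum $B$ of the bundle
instance satisfies $B+\sum_\tau m_\tau a(z_\tau)\le(1+\O(\eps))\opt$.
\end{lemma}

\begin{proof}
Move every junction of $F$ to its location, at a cost of at most
$7\gamma j$. In a tree of type $\tau$, give to the node $x$ the path
from $x'$ to $x$ and all edges incident to the components assigned to
$x$. For the root, the path is a new edge of length zero. Every edge of
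the tree is given to exactly one node. Taking the union over the
$m_\tau$ trees, with all copies of $x'$ identified with $s_c$ and all
copies of $x$ with $t_c$, we get a feasible graph for the main class.
The original junctions form the reserve classes, and joining them to
their locations costs at most $\gamma j$. The lemma follows from
Claim~\ref{cl:short} and (\ref{eq:counts}).
\end{proof}

\subsection{Balancing the trees}

Condition (\ref{eq:load}) bounds only the average size of the trees of
a type. We now bound each size. Let $b=\lceil\beta k\rceil$, so that
$\beta k\le b\le2\beta k$.

\begin{lemma}
\label{lem:balance}
For the guess that agrees with $F$, a bundle solution of length $W$ can
be turned in polynomial time into a forest on $P$ with $m$ trees, each
of at most $k+5b$ points, whose cost is at most
$W+\sum_\tau m_\tau a(z_\tau)+\O(\eps)\opt$.
\end{lemma}

\begin{proof}
Make the solution normal. We proceed in three steps.

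\emph{Forming beads.} Consider a main class $c$. While some vertex
outside the paths has at least $b$ vertices in its subtree, take a
lowest such vertex $v$. Its subtree has at most $5b$ vertices. Detach
$v$ from its parent and insert it, with its subtree, into the first
path just before $t_c$. This adds at most $2|vt_c|\le6\delta$ to the
length. Afterwards do the same with the at most ten subtrees that still
hang from $s_c$ and $t_c$. Call an inner vertex of a path, together
with its descendants, a \emph{bead}. The beads now partition $S_c$, and
each has at most $5b$ points. Over all classes we made at most
$n/b+10r_0\le\opt/\beta+10r_0$ insertions, of total cost
$\O(\eps)\opt$.

\emph{Exchanging paths.} Fix a type $\tau$ and put $k'=k-d_\tau$. A
\emph{draft} consists of one path, with its beads, from the main class
of each node of $\tau$. Its \emph{load} is the number of points in its
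beads. Distribute the paths arbitrarily into $m_\tau$ drafts. We will
freeze drafts one at a time, keeping the average load of the unfrozen
ones at most $k'$. By (\ref{eq:load}) this holds initially.

Suppose that an unfrozen draft $X$ has load greater than $k'+5b$. Then
another unfrozen draft $Y$ has load less than $k'$. Let $X_x$ and $Y_x$
be their sequences of beads at the node $x$. We transform $Y$ into $X$
node by node. At the node $x$ we pass through the sequences ``a prefix
of $X_x$ followed by a suffix of $Y_x$'': first the prefix grows from
empty to full, and then the suffix shrinks from full to empty. Each
step adds or removes one bead. Hence the first hybrid with load at
least $k'$ has load at most $k'+5b$.

Replace $X$ and $Y$ by this hybrid and its complement. At the current
node $x$, the complement uses the remaining prefix of $Y_x$ followed by
the remaining suffix of $X_x$. At every other node it uses the path not
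taken by the hybrid. Only two edges change: forward edges $pp'$ and
$qq'$ of the two paths at $x$ become $pq'$ and $qp'$. Each of $p',q'$
is a point of the class or the terminal $t_c$, so the length grows by
at most $2|p'q'|\le12\delta$. Freeze the hybrid. Since its load is at
least $k'$, the invariant is preserved.

After at most $m_\tau$ rounds all loads are at most $k'+5b$. Over all
types the exchanges cost at most $12\delta m=\O(\eps)\opt$.

\emph{Restoring the junctions.} Give each draft its own vertex at
$z(x)$ for every node $x$, and attach its paths to these vertices. The
result is a connected graph with at most $k+5b$ vertices. Take a
spanning tree rooted at the vertex of the root node and apply
Fact~\ref{fact:deg}. Then replace the vertex of each node $x$ by a
point of the reserve class of $x$, using a different point for each of
the $m_\tau$ drafts. This costs at most $7\gamma j=\O(\eps)\opt$ in
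total, and every point of $P$ now lies in exactly one tree.
\end{proof}

\subsection{PTAS for $k$-CMST}

It remains to remove the overload from the forest of
Lemma~\ref{lem:balance}. In each tree with more than $k$ points, apply
Fact~\ref{fact:deg} and take a lowest vertex whose subtree has at least
$5b$ points. This subtree has at most $25b\le50\beta k=\eps k/(2R)$
points, so it is not the whole tree. Detaching it leaves at most $k$
points.

Sort the at most $m$ detached subtrees by the location nearest to their
top vertex. At each location, divide them into groups of $2R/\eps$
subtrees and at most one smaller group. A group has at most $k$ points.
Join its top vertices to one of them, which becomes the root. There are
at most $\eps m/(2R)+Z$ groups, so by (\ref{eq:counts}) the additional
cost is at most
\[
  2\gamma m+R\Bigl(\frac{\eps m}{2R}+Z\Bigr)=\O(\eps)\,\opt .
\]

There are polynomially many guesses, and each gives a bundle instance
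with at most $2r_0$ classes and $\nu\le(2r_0+1)n$. By
Theorem~\ref{th:bundle} and Lemmas \ref{lem:guess} and
\ref{lem:balance}, one guess leads to a feasible forest of cost
$(1+\O(\eps))\opt$. Claims \ref{cl:small} and \ref{cl:few} cover the
other bounded instances, and Lemma~\ref{lem:rings} then gives our main
theorem.

\begin{theorem}
\label{th:main}
The $k$-CMST problem in the Euclidean plane, with $k$ part of the
input, has a deterministic PTAS. This holds for all opening costs that
satisfy {\rm(\ref{eq:lip})}, and in particular for any number of
origins.
\end{theorem}

\section{Approximating the bundle problem}
\label{sec:bundle}

In this section we prove Theorem~\ref{th:bundle}. We may assume
$\eta\le1/4$, and it suffices to reach length
$(1+\O(\eta))B+\O(\eta)D$. Points and terminals are both called
\emph{items}. Scale so that $D$ is a power of two with
$\nu/\eta\le D<2\nu/\eta$ and the items lie in $[0,D]^2$. An additive
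error of $\O(\nu)$ is then acceptable.

We treat the two requirements on $G_c$ by different means. Connectivity
is provided by a graph on quadtree cells that contain items of class
$c$, so that all branching can be moved to items. The $m_c$ paths are
provided by a flow, which may use each edge of that graph once for
free. The rest of the flow goes through portals, where it never
branches a tree.

\subsection{Cells, portals, and plans}

For a \emph{shift} $\xi\in\{0,\dots,D-1\}$, build the complete quadtree
of half-open squares with root $[-\xi,2D-\xi)^2$ and leaves of side
$1$. Its squares are called \emph{cells}. A cell $Q$ has side $w(Q)$
and center $o(Q)$. The smallest cell containing $C$ and $C'$ is
$C\vee C'$. Put $h=\log_2(2D)$ and
$L=\lceil h/\eta\rceil=\O(\log\nu)$, for fixed $\eta$.

Let $\Gamma$ be the following graph on the cells. A \emph{vertical}
edge joins each cell to its parent. A \emph{horizontal} edge joins
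distinct cells $C,C'$ of the same side $w$ whenever
\[
  |o(C)o(C')|\le2w/\eta \qquad\text{and}\qquad w(C\vee C')\le Lw .
\]
An edge $CC'$ of either kind has length $|o(C)o(C')|+2w(C)+2w(C')$. It
\emph{leaves} $Q$ if exactly one of $C,C'$ is contained in $Q$.

\begin{claim}
\label{cl:cut}
Only $\O(L/\eta^3)$ edges of $\Gamma$ leave any cell $Q$.
\end{claim}

\begin{proof}
At most one such edge is vertical. If a horizontal edge leaves $Q$ from
a cell $C\subseteq Q$ of side $w$, then $w\ge w(Q)/L$, and $o(C)$ is
within distance $2w/\eta$ of the boundary of $Q$. There are
$\O(w(Q)/(\eta w))$ such cells of side $w$, each of degree
$\O(\eta^{-2})$. Sum over the powers of two $w\ge w(Q)/L$.
\end{proof}

A \emph{charge} is an integer-valued function on the plane with finite
support, and $[x]$ is the unit charge at $x$. For a charge $f$, let
$\|f\|$ be the minimum total length of a multiset of directed segments
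for which outdegree minus indegree equals $f$ at every point. It is
infinite if the values of $f$ do not sum to zero. This function is
subadditive, and is computed by a minimum cost flow algorithm.

Place $L$ equally spaced \emph{portals} $p_1,\dots,p_L$ on the boundary
of each cell $Q$. A charge is \emph{simple} for $Q$ if it has the form
\[
  u\,[p_1]+\lambda\sum_{i=1}^L z_i\,[p_i]
  \qquad\text{with integers}\quad
  |u|\le2\nu,\quad 1\le\lambda\le2\nu,\quad \sum_i|z_i|\le L .
\]
There are $\O(\nu^2 8^L)$ simple charges for $Q$, a polynomial number.

\begin{lemma}
\label{lem:round}
If $g$ is a sum of $N\le2\nu$ terms $\pm[x]$ with $x$ on the boundary
of $Q$, then $\|f-g\|=\O(N\,w(Q)/L)$ for some charge $f$ simple for
$Q$.
\end{lemma}

\begin{proof}
Assume $N\ge1$ and put $\lambda=\lceil N/L\rceil$, so that
$\lambda-1\le N/L$. List the positive terms in their order along the
boundary, and cut the list into consecutive groups of $\lambda$ terms,
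with fewer than $\lambda$ left over. Move each group onto its first
term. The groups span boundary arcs with disjoint interiors, so this
costs at most $(\lambda-1)\cdot4w(Q)$. Next move each group to the
nearest portal, at a cost of at most $4w(Q)/L$ per term. Move the
leftover terms to $p_1$, at a cost of at most $(\lambda-1)\cdot2w(Q)$.
Do the same with the negative terms. There are at most
$N/\lambda\le L$ groups in all, so the result is simple.
\end{proof}

A \emph{plan} consists of the following.
\begin{enumerate}
\item A partition of $P$ into sets $S_c\subseteq P_c$ with $|S_c|=n_c$.
  The items of class $c$ are the points of $S_c$ and the terminals
  $s_c,t_c$.
\item For each class $c$, a connected subgraph $H_c$ of $\Gamma$, some
  of whose edges are oriented. Every cell of $H_c$ contains an item of
  class $c$, and every leaf containing such an item belongs to $H_c$.
\item For each class $c$ and cell $Q$, a simple charge $f_{c,Q}$, which
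  is zero for the root.
\end{enumerate}
Let $\sigma_{c,Q}$ be the number of oriented edges of $H_c$ with head
$Q$ minus the number with tail $Q$, increased by $m_c$ if $Q$ is the
leaf of $s_c$ and decreased by $m_c$ if $Q$ is the leaf of $t_c$. The
\emph{cost} of the plan is
\begin{equation}
\label{eq:plan}
  \sum_c\Bigl(\ell(H_c)+\sum_Q\Bigl\|\,\sigma_{c,Q}\,[o(Q)]
  +\sum_{Q'\text{ child of }Q}f_{c,Q'}-f_{c,Q}\Bigr\|\Bigr).
\end{equation}

\subsection{From plans to solutions and back}

\begin{lemma}
\label{lem:sound}
A plan of finite cost $W$ yields in polynomial time a bundle solution
of length at most $W+\O(\nu)$.
\end{lemma}

\begin{proof}
Fix a class $c$. For each cell $C$ of $H_c$ choose an item
$\rho(C)\in C$ of class $c$. Replace each edge $CC'$ by
$\rho(C)\rho(C')$, keeping its orientation, and join every item of the
class to the item chosen for its leaf. This gives a connected
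multigraph on $S_c\cup\{s_c,t_c\}$.

The charges $f_{c,Q}$ cancel when the expressions inside the norms in
(\ref{eq:plan}) are added up. So the sum of these norms is at least
$\|\sum_Q\sigma_{c,Q}[o(Q)]\|$. Moving the terms of this last charge
from centers to items turns it into
\[
  g=m_c[s_c]-m_c[t_c]
   +\sum_{C\to C'\text{ in }H_c}\bigl([\rho(C')]-[\rho(C)]\bigr).
\]
The move costs at most $w(C)+w(C')$ for each oriented edge and
$\O(m_c)$ for the terminals. Add to the multigraph arcs of total length
$\|g\|$ that realize $g$. They can be taken between items of class $c$,
with arcs of length zero between coinciding items. Together with the
oriented edges they form an integral flow of value $m_c$ from $s_c$ to
$t_c$. Hence the multigraph has $m_c$ edge-disjoint $s_c$--$t_c$ paths.

Finally, $|\rho(C)\rho(C')|+w(C)+w(C')$ is at most the length of $CC'$
in $\Gamma$, and the edges inside the leaves have total length
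$\O(\nu)$.
\end{proof}

\begin{lemma}
\label{lem:complete}
For some shift there is a plan of cost at most
$(1+\O(\eta))B+\O(\nu)$.
\end{lemma}

\begin{proof}
Take a normal optimal solution, keep its partition, and orient its
paths from $s_c$ to $t_c$. Ignore the edges with both ends in one leaf.
For any other edge $e=uv$, let $U,V$ be the leaves of $u,v$, and put
$y_e=|o(U)o(V)|\le|uv|+2$ and $Q_e=U\vee V$. Let $w_e$ be the least
power of two that is at least
\[
  \max\{1,\ \eta y_e,\ w(Q_e)/L\}.
\]
Then $w_e\le w(Q_e)/2$. The cells $C\supseteq U$ and $C'\supseteq V$ of
side $w_e$ are therefore distinct, and $C\vee C'=Q_e$. Moreover
$|o(C)o(C')|\le y_e+2w_e\le2w_e/\eta$, so $CC'$ is a horizontal edge.
Map $e$ to the path in $\Gamma$ that climbs from $U$ to $C$, crosses to
$C'$, and descends to $V$. Its horizontal edge has length
$y_e+\O(w_e)$, and its vertical edges have total length $\O(w_e)$.

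Fix a class $c$. Let $H_c$ be the union of these paths over the edges
of $G_c$ and of the leaves with items of class $c$. It satisfies
condition~2. For each horizontal edge of $H_c$ choose one edge of $G_c$
mapped to it as its \emph{owner}. If the owner is oriented, orient the
horizontal edge in the same way. All other edges stay unoriented.

A \emph{shipment} is an ordered pair of distinct cells. An oriented
edge $u\to v$ of $G_c$ creates the shipments $(U,C)$ and $(C',V)$ if it
is an owner, and the shipment $(U,V)$ otherwise. Pairs of equal cells
are omitted. The shipments and the oriented edges of $H_c$ form a flow
of value $m_c$ from the leaf of $s_c$ to the leaf of $t_c$. Thus the
number of shipments that start at $Q$, minus the number that end at
$Q$, is $\sigma_{c,Q}$.

Next we define a charge $g_Q$ on the boundary of each cell $Q$. If a
shipment $(A,A')$ has $A\subseteq Q$ and $A'\not\subseteq Q$, it
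contributes $[x]$, where $x$ is the first boundary point of $Q$ on the
segment from $o(A)$ to $o(A')$. Such a point exists, because $A'$ is
either disjoint from $Q$ or a proper ancestor of $Q$, and in both cases
$o(A')$ is not interior to $Q$. Symmetrically, if $A'\subseteq Q$ and
$A\not\subseteq Q$, the shipment contributes $-[x]$, where $x$ is the
first boundary point seen from $o(A')$.

As $Q$ runs along the quadtree path from $A$ to $A'$, these points
appear in order on the segment and cut it into pieces, one for each
cell of the path. The shipment contributes to
$\sigma_{c,Q}[o(Q)]+\sum_{Q'}g_{Q'}-g_Q$ exactly the difference of the
unit charges at the two ends of the piece of $Q$. So with $g_Q$ in
place of $f_{c,Q}$, the norms in (\ref{eq:plan}) sum to at most the
total length $\sum|o(A)o(A')|$ of the shipments.

Now obtain $f_{c,Q}$ from $g_Q$ by Lemma~\ref{lem:round}. Each rounding
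error enters two norms. A shipment created by $e$ contributes only to
cells inside $Q_e$, and to at most two of each side, so it is
responsible for a total error of $\O(w(Q_e)/L)$.

The length $y_e$ is paid at most once: by a horizontal edge if $e$ is
an owner, and by a shipment if $e$ is oriented and is not an owner.
Hence the plan costs at most
\[
  \sum_e\Bigl(y_e+\O\bigl(1+\eta y_e+w(Q_e)/L\bigr)\Bigr).
\]
Choose the shift uniformly at random. The numbers $y_e$ do not depend
on it. For $0\le i<h$, the leaves $U$ and $V$ lie in different cells of
side $2^i$ with probability at most $2y_e/2^i$. So the expectation of
$w(Q_e)$ is at most $4hy_e\le4\eta Ly_e$. Since
$\sum_e y_e\le B+2\nu$, the lemma follows.
\end{proof}

\subsection{Finding a cheapest plan}

\begin{lemma}
\label{lem:dp}
For fixed $r$ and $\eta$ and a given shift, a cheapest plan can be
found in time polynomial in $\nu$.
\end{lemma}

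\begin{proof}
For each class, an edge of $\Gamma$ has one of four \emph{states}:
absent, unoriented, or oriented in one of two ways. A \emph{partial
plan} for $Q$ specifies the classes of the points in $Q$, the states of
all edges incident to cells contained in $Q$, and the charges of these
cells. It must respect the allowed sets, and a cell with an edge
present in $H_c$ must contain an item of class $c$. Its cost is the sum
of the norms of its cells in (\ref{eq:plan}), plus half the length of
every present edge for each of its ends inside $Q$.

The \emph{signature} of a partial plan records the number of points of
each class in $Q$, the states of the edges leaving $Q$, and the charges
$f_{c,Q}$. By Claim~\ref{cl:cut} there are
$\nu^{\O(r)}2^{\O(rL/\eta^3)}$ signatures, a polynomial number. Apart
from connectivity, the rest of a plan depends on the partial plan only
through its signature.

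To handle connectivity, let $H$ be the disjoint union of the graphs
$H_c$ with one new vertex, joined to the leaf of $s_c$ in $H_c$ for
every $c$. We regard the new vertex as lying outside all cells. Then
$H$ is connected if and only if every $H_c$ is. The signature
determines the set $X$ of edges of $H$ that leave $Q$, and
$|X|=\O(rL/\eta^3)$. We discard a partial plan if some component of the
part of $H$ inside $Q$ is incident to no edge of $X$. Otherwise these
components define a partition of $X$.

We process the cells from the leaves upwards. For a leaf we try all
signatures and test by bipartite matching whether the numbers of points
can be realized. For any other cell $Q$ we try all choices of one
stored partial plan for each child, of the states of the edges at $Q$,
and of the charges $f_{c,Q}$, and keep the consistent ones. Then, for
each signature, we apply Fact~\ref{fact:rank} to the partitions of $X$
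weighted by cost, and store at most $2^{|X|}$ partial plans. If $X$ is
empty we store a cheapest one. There are $\O(D^2)$ cells, so the total
time is polynomial. At the root, every stored entry with the numbers
$n_c$ and zero charges is a plan, and we return the cheapest.

For correctness, we maintain a cheapest plan whose restrictions to all
maximal processed cells are stored. When $Q$ is processed, the
restriction of this plan to $Q$ is one of the candidates. (At a leaf,
there is a candidate with the same signature, cost and partition.)
Suppose $X$ is nonempty. The components of $H$ outside $Q$ define a
partition $\pi^*$ of $X$. Each of them is incident to $X$, and $\pi^*$
fits the inner partition, because $H$ is connected. By
Fact~\ref{fact:rank}, some stored partial plan with the same signature
and no larger cost also fits $\pi^*$. Substituting it keeps $H$
connected and changes nothing outside $Q$. If $X$ is empty, then $H$
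has no vertex inside $Q$, and the substitution is immediate.
\end{proof}

We run this algorithm for all $D$ shifts and convert the cheapest plan
by Lemma~\ref{lem:sound}. By Lemma~\ref{lem:complete} the solution has
length at most $(1+\O(\eta))B+\O(\nu)$, and $\nu\le\eta D$. This proves
Theorem~\ref{th:bundle}.

\section{Final remarks}

We have shown that the capacitated minimum spanning tree problem in the
plane has a PTAS for every capacity. Rings and locations, introduced in
\cite{ACL09} for tours of moderate capacity, leave a constant number of
types of trees. Within one type, a single exchange per tree nearly
equalizes the sizes. What remains is a problem about connectivity and
flow with a constant number of classes, and this can be solved without
Steiner points.

The exponent of our running time is doubly exponential in $1/\eps$, and
we do not know whether it can be made independent of $\eps$. We also
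rely on the boundary of a cell being a curve, in Claim~\ref{cl:cut} and
Lemma~\ref{lem:round}, so our proof does not give polynomial time in
higher dimensions.

Two generalizations are not covered. If the points have arbitrary
demands, the problem contains bin packing, and no ratio below $3/2$ is
possible unless $\mathcal P=\mathcal{NP}$. If the opening costs violate
(\ref{eq:lip}), the radial bound and the ring decomposition both fail.
Whether the airports and railways problem in the plane has a PTAS for
arbitrary opening costs remains open.

\end{document}
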